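\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\ico}{\Lambda_{\mathrm{ico}}}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\noindent{\large\sc On the universality of the face numbers of convex polytopes}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract.} {\small We show that the numbers of faces of a convex polytope can prescribe its shape. For every polytope $\Pi$ with real algebraic vertices there is an $f$-vector that is realized by one or two polytopes up to projective equivalence, each having a projective copy of $\Pi$ as a face. Some $f$-vectors belong to no rational polytope, and hence to no projective toric variety; we give an explicit one in dimension $26$. Recognizing the $f$-vectors of polytopes is at least as hard as the existential theory of the reals. Recognizing those of rational polytopes is equivalent to Hilbert's tenth problem over $\Q$.}

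\bigskip
\noindent{\sc Sur l'universalit\'e des nombres de faces des polytopes convexes}

\bigskip
\noindent{\bf R\'esum\'e.} {\small Pour tout polytope $\Pi$ \`a sommets alg\'ebriques r\'eels il existe un $f$-vecteur r\'ealis\'e, \`a \'equivalence projective pr\`es, par un ou deux polytopes, chacun ayant pour face une copie projective de $\Pi$. Certains $f$-vecteurs n'appartiennent \`a aucun polytope rationnel; nous en donnons un en dimension $26$. Reconna\^{\i}tre les $f$-vecteurs des polytopes est au moins aussi difficile que la th\'eorie existentielle des r\'eels. Reconna\^{\i}tre ceux des polytopes rationnels \'equivaut au dixi\`eme probl\`eme de Hilbert sur $\Q$.}

\subsection*{Introduction}

Let $\D$ be a convex polytope of dimension $d$, let $f_j$ be the number of its $j$-dimensional faces, and let $f(\D)=(f_0,\dots,f_{d-1})$ be its $f$-vector. If $\D$ is rational, it is the moment polytope of a projective toric variety. This variety has $f_j$ torus orbits of dimension $j$, and hence $\sum_{j=0}^d f_j(q-1)^j$ points over the field with $q$ elements. Prato \cite{p1,p2} extended Delzant's construction \cite{d} to all simple polytopes, rational or not, by introducing quasifolds, and Battaglia \cite{b1} went on to treat nonsimple polytopes.

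In the simple case no new numbers appear. The Betti numbers of a toric quasifold depend only on $f(\D)$ \cite{b2}, a small perturbation makes $\D$ rational, and the possible $f$-vectors are listed by the $g$-theorem of Billera--Lee and Stanley \cite{bl,s}. In the nonsimple case Perles found combinatorial types with no rational realization \cite[\S5.5]{g}. Yet the inequalities that the hard Lefschetz theorem gives for rational polytopes hold for all polytopes, by Karu's theorem \cite{k}. Two questions then arise. Do nonrational polytopes have face numbers that rational ones cannot have? And is there a description of the $f$-vectors of all polytopes comparable to the $g$-theorem?

We show that the answer to the first question is yes. For the second, we show that deciding whether a vector is an $f$-vector is at least as hard as deciding whether a system of polynomial equations has a real solution. Both facts are instances of a universality phenomenon: an $f$-vector alone can force any rank three matroid, any real number field, and any algebraic polytope as a face (Theorems~\ref{matroid}, \ref{fields} and~\ref{main}). The key is that a gap in the exponents of the face polynomial forces the Gale diagram to be centrally symmetric.

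The universality theorems of Mn\"ev \cite{m} and Richter-Gebert \cite{rg} prescribe the whole face lattice. So does the theorem of Adiprasito and Padrol \cite{ap} that every algebraic polytope is a face of a projectively unique one. Here only $d$ integers are prescribed. Brinkmann and Ziegler \cite{bz} separated the $f$-vectors of polytopes from those of cellular spheres, and Sj\"oberg--Ziegler \cite{sz} and Nevo \cite{n} studied other measures of the complexity of sets of $f$-vectors. To our knowledge no $f$-vector was known to separate real from rational polytopes. Our examples do not settle this in dimensions $4$ to $25$.

We use three classical tools: Lawrence polytopes, von Staudt's constructions, and the device, familiar from the study of Tutte polynomials, of repeating the points of a configuration. Bayer and Sturmfels \cite{bs} showed that the face numbers of a Lawrence polytope depend only on its matroid. Our argument goes in the opposite direction.

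\subsection*{Definitions and results}

We first fix the terminology. The letter $K$ always denotes a subfield of $\R$.

\begin{defn}[Field of definition, projective equivalence]
A polytope is \emph{defined over $K$} if the coordinates of its vertices lie in $K$. It is \emph{rational} if it is defined over $\Q$, and \emph{algebraic} if it is defined over a real number field. Two polytopes $\D,\D'$ are \emph{projectively equivalent} if the cones generated by $\D\times\{1\}$ and $\D'\times\{1\}$ are linearly isomorphic.
\end{defn}

In toric geometry one often asks only that the normal fan be rational. This gives the same $f$-vectors, since the support functions of the polytopes with a given rational normal fan form a relatively open rational cone.

\begin{defn}[Gale diagram]
Let $\D$ be a $d$-polytope with vertices $v_1,\dots,v_n$, and put $r=n-d-1$. A \emph{Gale diagram} of $\D$ is a family $b_1,\dots,b_n$ spanning $\R^r$ such that the affine dependencies of the $v_i$ are exactly the vectors $(\langle\lambda,b_i\rangle)_{i}$, $\lambda\in\R^r$. For any family of vectors $b_i$, a set $X$ of indices is a \emph{coface} if $\sum_{i\in X}c_ib_i=0$ for some $c_i>0$; the empty set is a coface. We write $\rk X$ for the dimension of the span of the $b_i$, $i\in X$.
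\end{defn}

We use the following standard facts \cite[\S5.4]{g}, \cite[Lecture 6]{z}.
\begin{itemize}
\item[(G1)] The vertex sets of the faces of $\D$, including $\emptyset$ and $\D$, are the complements of the cofaces. The face given by $X$ has dimension $n-1-|X|-(r-\rk X)$.
\item[(G2)] A family with sum zero is the Gale diagram of a polytope if every open linear half-space contains at least two of its members. Polytopes defined over $K$ correspond to diagrams in $K^r$.
\item[(G3)] Two polytopes are projectively equivalent if their Gale diagrams agree up to order, a linear isomorphism, and positive rescaling of the individual vectors.
\end{itemize}

The hyperplanes orthogonal to the nonzero members of a spanning family cut $\R^r$ into relatively open cones, which we call \emph{cells}. The origin is a cell. The cells of dimension $r$ are the \emph{chambers}.

\begin{defn}[Weighted configuration, Lawrence polytope]
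A \emph{weighted configuration} $(S,w)$ of rank $r\ge2$ is a finite spanning set $S\subset\PP^{r-1}(\R)$ with a positive integer $w(p)$ attached to each point. The weight $w(F)$ of a subset is the sum of the weights of its points, and we put $N=w(S)$. The configuration is \emph{spread} if every hyperplane contains weight at most $N/3$.

Choose a vector $u_p$ representing each $p\in S$. The \emph{Lawrence polytope} $\La(S,w)$ is the polytope whose Gale diagram consists of $w(p)$ copies of $u_p$ and $w(p)$ copies of $-u_p$, for all $p$.
\end{defn}

If $(S,w)$ is spread then $N\ge3$, and $\La(S,w)$ exists by (G2). It has $2N$ vertices and dimension $2N-r-1$, and it is well defined up to projective equivalence.

A \emph{flat} of $S$ is its intersection with a projective subspace, possibly empty. For a flat $F$, let $c(F)\ge1$ be the number of cells whose elements are orthogonal to exactly the points of $F$. These cells have dimension $r-\rk F$. The \emph{flat polynomial} of $(S,w)$ is
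\[
G(z)=\sum_{F\text{ flat}}(-1)^{r-\rk F}\,c(F)\,z^{w(F)} .
\]
Its leading term is $z^N$.

\begin{ex}[Icosahedral configuration]\label{icoex}
The $30$ vertices of the icosidodecahedron, that is the roots of $H_3$, give $15$ points of $\PP^2(\Q(\sqrt5))$. They span $6$ lines with five points, $10$ with three points and $15$ with two points. With all weights equal to $1$ this configuration is spread, and
\[
G(z)=z^{15}-12z^5-20z^3-30z^2+180z-120 .
\]
Its Lawrence polytope $\ico$ has dimension $26$ and $30$ vertices.
\end{ex}

Our first result says that such polytopes can be recognized, among all convex polytopes, by counting faces.

\begin{thm}[Recognition]\label{recog}
Let $(S,w)$ be spread. Every polytope $\D$ with the $f$-vector of $\La(S,w)$ is projectively equivalent to the Lawrence polytope of a weighted configuration $(S',w')$ with the same rank and the same flat polynomial. If $\D$ is defined over $K$, one can take $S'\subset\PP^{r-1}(K)$.
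\end{thm}

For Example~\ref{icoex} we obtain a little more.

\begin{thm}[A nonrational $f$-vector]\label{ico}
If a polytope defined over $K$ has the $f$-vector of $\ico$, then $\sqrt5\in K$. Moreover $f(\ico)$ violates a linear inequality that is satisfied by the $f$-vectors of all rational $26$-polytopes with $30$ vertices.
\end{thm}

Recall that a \emph{simple matroid of rank three} is a finite set of points together with at least two subsets, called lines, such that every line has at least two points and any two points lie on exactly one line. It is \emph{representable over $K$} if its points can be placed injectively in $\PP^2(K)$ so that three of them are collinear exactly when they lie on one of its lines.

\begin{thm}[Matroids]\label{matroid}
From a simple matroid $M$ of rank three one can compute, in polynomial time, an integer vector $f(M)=(f_0,\dots,f_{d-1})$ with $f_0=d+4$ and with the following property. For every $K$, the vector $f(M)$ is the $f$-vector of a polytope defined over $K$ if and only if $M$ is representable over $K$.
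\end{thm}

The class $\exists\R$ consists of the decision problems that reduce in polynomial time to the existence of a real solution of a system of integer polynomial equations. It contains NP.

\begin{cor}[Complexity]\label{complexity}
Deciding whether an integer vector $(f_0,\dots,f_{d-1})$ is the $f$-vector of a convex polytope is $\exists\R$-hard, and it is $\exists\R$-complete for vectors with $f_0=d+4$. There is an algorithm that recognizes the $f$-vectors of rational polytopes if and only if there is one that decides whether an integer polynomial has a rational zero.
\end{cor}

Here $d$ is part of the input. Thus no description of all $f$-vectors can be checked in polynomial time unless $\mathrm{P}=\exists\R$. The second statement applies equally to the point-counting polynomials of projective toric varieties.

\begin{thm}[Number fields]\label{fields}
Let $K_0\subset\R$ be a number field. For every sufficiently large $d$ there is a $d$-polytope $\D$ with the following property: if a polytope defined over $K$ has the $f$-vector of $\D$, then $K_0\subset K$.
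\end{thm}

Finally we determine exactly which shapes an $f$-vector can force.

\begin{thm}[Universality]\label{main}
For every algebraic polytope $\Pi$ there is an integer vector $f$ such that:
\begin{enumerate}
\item the polytopes with $f$-vector $f$ form one or two projective equivalence classes, and exactly one if $\Pi$ is rational;
\item each of them has a face projectively equivalent to $\Pi$.
\end{enumerate}
Conversely, if the second property holds for a polytope $\Pi$ and the $f$-vector $f$ of some polytope, then $\Pi$ is projectively equivalent to an algebraic polytope.
\end{thm}

\subsection*{Proofs}

Throughout we write $y=z-1$. To a $d$-polytope $\D$ with $n$ vertices we attach the \emph{face polynomial}
\[
\Phi(z)=\sum_{j=-1}^{d}f_j\,y^{\,n-1-j},\qquad f_{-1}=f_d=1 .
\]
By (G1),
\begin{equation}\label{phi}
\Phi(z)=\sum_{X\text{ coface}}y^{\,|X|+r-\rk X}.
\end{equation}
To any family $b_1,\dots,b_n$ spanning $\R^r$, $r\ge1$, we attach
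\[
E(z)=\sum_{\sigma\text{ cell}}(-1)^{\dim\sigma}z^{\nu(\sigma)},\qquad
\nu(\sigma)=\#\{i:\langle\lambda,b_i\rangle\ge0\}\quad(\lambda\in\sigma).
\]
For the Gale diagram of $\La(S,w)$, a cell belonging to the flat $F$ has $\nu=N+w(F)$. Hence in that case
\begin{equation}\label{EG}
E(z)=z^NG(z).
\end{equation}

\begin{lem}\label{euler}
For every spanning family,
\begin{equation}\label{E}
E(z)=\sum_{X\text{ \rm coface}}(-1)^{r-\rk X}y^{|X|}.
\end{equation}
Moreover:
\begin{enumerate}
\item[\rm(a)] $E(1)=(-1)^r$ and $E'(1)=(-1)^r\zeta$, where $\zeta$ is the number of zero vectors;
\item[\rm(b)] the lowest term of $E$ has degree $\min_\sigma\nu(\sigma)$, and its coefficient has sign $(-1)^r$;
\item[\rm(c)] if the family is a Gale diagram and no linear hyperplane contains more than $h$ of its members, then $\deg(\Phi-E)\le h+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Expand $z^{\nu(\sigma)}=(1+y)^{\nu(\sigma)}$ as a sum over subsets. This gives
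\[
E=\sum_Xy^{|X|}\sum_{\sigma\subset X^\vee}(-1)^{\dim\sigma},\qquad
X^\vee=\{\lambda:\langle\lambda,b_i\rangle\ge0\text{ for all }i\in X\}.
\]
The inner sum is the Euler characteristic with compact supports of the closed cone $X^\vee$. It is $(-1)^{\dim X^\vee}$ if $X^\vee$ is a linear subspace, and $0$ otherwise. Now $X^\vee$ is a subspace if and only if the cone generated by the $b_i$, $i\in X$, is a subspace, that is, if and only if $X$ is a coface. Its dimension is then $r-\rk X$. This proves \eqref{E}. Statement (a) follows, because $\{i\}$ is a coface exactly when $b_i=0$.

If $\lambda$ is not in a chamber, it is orthogonal to some $b_i\neq0$. Replacing it by $\lambda-\varepsilon b_i$, with $\varepsilon>0$ small, strictly decreases $\nu$. So the minimum of $\nu$ is attained only on chambers, which gives (b).

In the difference of \eqref{phi} and \eqref{E} the cofaces of rank $r$ cancel. A set $X$ of smaller rank can be enlarged by $r-1-\rk X$ indices to a set of rank $r-1$. Hence $|X|+r-\rk X\le h+1$, which gives (c).
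\end{proof}

The next lemma is a standard fact on neighborly polytopes.

\begin{lem}\label{neigh}
A polytope with $n$ vertices satisfies $f_{j-1}\le\binom nj$ for $1\le j\le n$. If equality holds, every open linear half-space contains at least $j+1$ members of its Gale diagram.
\end{lem}

\begin{proof}
Each $(j-1)$-face is affinely spanned by $j$ of its vertices, and these determine it. This gives the inequality. In the case of equality, every set of $j$ vertices spans a $(j-1)$-face, and no two such sets span the same face. So all these sets are affinely independent, and each is the full vertex set of a face. By (G1) the complement of every $j$-set is then a coface of rank $r$.

Suppose that $\langle\lambda,b_i\rangle>0$ for at most $j$ indices. Then $\langle\lambda,b_i\rangle\le0$ on a coface $X$ of rank $r$. The positive dependency on $X$ forces equality for all $i\in X$, so $\lambda=0$.
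\end{proof}

Call a Gale diagram \emph{balanced} if it has no zero vector and opposite rays always contain the same number of its members. By (G3), a polytope with a balanced diagram in $K^r$ is projectively equivalent to $\La(S',w')$ for some $S'\subset\PP^{r-1}(K)$, and \eqref{EG} holds for it. The following lemma is the heart of the paper.

\begin{lem}[Gap lemma]\label{gap}
Let $N\ge3$, $r\ge2$, $n=2N$ and $m=\lceil 2N/3\rceil$. Let $E_0$ be a polynomial such that
\begin{equation}\label{E0}
E_0(z)=z^n+\sum_{j=N}^{n-m}e_jz^j,\qquad E_0(1)=(-1)^r,\qquad E_0'(1)=0 .
\end{equation}
Let $\D_1,\dots,\D_s$ be polytopes of dimension $n-r-1$ with $n$ vertices, and let a bar denote the average over them for some positive weights of sum $1$. If $\deg(\overline\Phi-E_0)\le m+1$, then every $\D_\alpha$ has a balanced Gale diagram, and $\overline E=E_0$.
\end{lem}

\begin{proof}
We have $2\le m<N$, so $\deg(\overline\Phi-z^n)\le n-m$. The coefficient of $y^{n-m+1}$ then shows that the average of $f_{m-2}$ is $\binom n{m-1}$. By Lemma~\ref{neigh}, each $\D_\alpha$ has $f_{m-2}=\binom n{m-1}$, and each open half-space contains at least $m$ members of its diagram.

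This has two consequences. First, $\nu\ge m$ on every cell, so $\overline E$ has no term of degree less than $m$. Second, a hyperplane contains at most $n-2m\le m$ members of each diagram, so $\deg(\overline\Phi-\overline E)\le m+1$ by Lemma~\ref{euler}(c). Therefore
\[
\overline E-E_0=az^m+bz^{m+1}
\]
for some real $a,b$. Compare values and derivatives at $z=1$, using Lemma~\ref{euler}(a). We get $a+b=0$ and $b=(-1)^r\overline\zeta$.

If $\overline\zeta>0$, the lowest term of $\overline E$ is $-(-1)^r\overline\zeta z^m$, because $m<N$. But by Lemma~\ref{euler}(b) the lowest coefficient of $\overline E$ has sign $(-1)^r$. Hence $\overline\zeta=0$. So there are no zero vectors, and $\overline E=E_0$.

Now $\overline E$ has no term of degree less than $N$. By Lemma~\ref{euler}(b) again, $\nu\ge N$ on every chamber of every diagram. Since $\nu(\sigma)+\nu(-\sigma)=2N$ for a chamber $\sigma$, we have $\nu=N$ on all chambers. When one crosses the hyperplane $b_i^\perp$ at a general point, $\nu$ changes by the difference between the numbers of members on the rays through $b_i$ and $-b_i$. These two numbers are therefore equal.
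\end{proof}

\begin{proof}[Proof of Theorem~\ref{recog}]
Put $E_0=z^NG$. Proper flats have weight at most $\lfloor N/3\rfloor=N-m$. So \eqref{E0} holds, by \eqref{EG} and Lemma~\ref{euler}(a). A hyperplane contains at most $2N/3\le m$ members of the Gale diagram of $\La(S,w)$, so its face polynomial satisfies $\deg(\Phi-E_0)\le m+1$. The polytope $\D$ has the same face polynomial, and we apply Lemma~\ref{gap} with $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ico}]
Suppose that $f(\ico)$ is an average, with positive weights, of the $f$-vectors of $26$-polytopes $\D_\alpha$ with $30$ vertices. We show that if one of the $\D_\alpha$ is defined over $K$, then $\sqrt5\in K$. The case of a single polytope is the first assertion. The general case shows that $f(\ico)$ lies outside the convex hull of the finitely many $f$-vectors of rational $26$-polytopes with $30$ vertices, which is the second.

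Lemma~\ref{gap} applies as in the previous proof. So each $\D_\alpha$ comes from a weighted configuration $S_\alpha$ of rank $3$ and total weight $15$, and the average of their flat polynomials is the polynomial of Example~\ref{icoex}. By \eqref{E}, the coefficient of $y^2$ in $E$ is $\sum_pw(p)^2$. This is at least $15$ and has average $15$. So all weights are $1$, and each $S_\alpha$ has $15$ points. Let $t_j$ be the number of its lines with exactly $j$ points. The coefficients of $z^5$ and $z^3$ give $\overline{t_5}=6$ and $\overline{t_3}=10$.

Six lines $L_1,\dots,L_6$ with five points each cover at least $5+4+3+2+1=15$ points. Equality forces any two of them to meet in the configuration and no three to be concurrent. The configuration then consists of the points $L_a\cap L_b$. Any other line contains at most three of these points, since their index pairs must be disjoint. Thus $t_5\le6$ always, and so $t_5=6$ for every $\alpha$.

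The rest is the classical computation for the Clebsch hexagon; see \cite{dye}. In the dual plane the $L_a$ are six points $P_1,\dots,P_6$, no three of them collinear. The number $t_3$ counts the partitions $ab|cd|ef$ of $\{1,\dots,6\}$ for which the lines $P_aP_b$, $P_cP_d$, $P_eP_f$ are concurrent. Each pair $ab$ occurs in three partitions. At most two of them are concurrent, because the three diagonal points of the quadrangle formed by the other four points are not collinear. Hence $3t_3\le2\cdot15$. It follows that $t_3=10$ for every $\alpha$, and that each pair occurs in exactly two concurrent partitions.

Let $S_\alpha\subset\PP^2(K)$. The line $P_5P_6$ passes through two diagonal points of $P_1P_2P_3P_4$. So there are affine coordinates $(\xi,\eta)$ over $K$ in which $P_1,\dots,P_4$ are the points $(\pm1,\pm1)$ and $P_5,P_6$ are at infinity. Let $s,u\in K\setminus\{0,\pm1\}$ be the slopes of $P_5,P_6$.

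Consider the diagonal $\eta=\xi$. Its partition containing $56$ is not concurrent, so the other two are. Thus the line of slope $s$ through $(1,-1)$ and the line of slope $u$ through $(-1,1)$ meet on it. This means $\xi+1=s(\xi-1)$ and $\xi-1=u(\xi+1)$, whence $su=1$.

Consider the side $\eta=1$. One of its partitions not containing $56$ is concurrent. After exchanging $s$ and $u$ if necessary, the lines of slopes $s$ and $u$ through $(-1,-1)$ and $(1,-1)$ meet on it. This means $-1+2/s=1+2/u$. Therefore $s^2+s-1=0$, and $\sqrt5\in K$.
\end{proof}

For the remaining theorems we use the weights as labels.

\begin{lem}\label{labels}
\emph{(a)} Let $w_1,\dots,w_k$ be distinct integers in $[W,2W)$, $W\ge1$. Suppose that the flat polynomial of $(S',w')$ has degree $\sum w_i$, and that the exponents in $(0,2W)$ occurring in it are exactly the $w_i$. Then $S'$ consists of $k$ points, of weights $w_1,\dots,w_k$.

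\emph{(b)} Suppose that the weights of $(S,w)$ lie in $[W,2W)$ and that distinct subsets of $S$ have distinct weights. If $(S',w')$ has the same flat polynomial, there is a bijection $S\to S'$ that preserves the weights and the ranks of all subsets.
\end{lem}

\begin{proof}
(a) The nonempty flats of least weight are points, and all points contribute with the same sign. So the least positive exponent is the least weight of a point. Hence all points of $S'$ have weight at least $W$, and every flat with weight in $(0,2W)$ is a point. Thus each $w_i$ is the weight of a point. These $k$ points exhaust the total weight.

(b) Part (a) gives a bijection that preserves weights. Distinct subsets then have distinct weights on both sides, so there is no cancellation in either polynomial. On both sides a subset is a flat if and only if its weight occurs as an exponent. The flats determine the ranks.
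\end{proof}

\begin{proof}[Proof of Theorem~\ref{matroid}]
\emph{The construction.} To each line of $M$ with at least three points add one new point, its \emph{marker}. Then add points lying on none of the existing lines, until the number $k$ of points is at least five times the size of every line. Declare every pair not yet on a line to be a line, and call the result $M^+$. Since $K$ is infinite, the new points can be added one at a time, in general position, to any representation of $M$. So $M^+$ is representable over $K$ if and only if $M$ is.

Number the points of $M^+$ from $1$ to $k$, and put
\[
W=8k^3,\qquad w_i=W+2ki^2+i,\qquad N=\textstyle\sum_i w_i,\qquad n=2N,\qquad d=n-4 .
\]
Then $W<w_i<3W/2$. So pairs have weight in $(2W,3W)$, and larger sets have weight above $3W$. The weight of a pair $\{i,j\}$ determines $i+j$, which is less than $2k$, and then $i^2+j^2$; hence it determines the pair. Every line $L$ has weight $w(L)<\frac{3W}2\cdot\frac k5<N/3$.

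Let $\ell$ be the number of lines, let $d_i$ be the number of lines through $i$, and put $c=2-2\ell+2\sum_id_i$. Define
\begin{align*}
G_M&=z^N-2\sum_Lz^{w(L)}+2\sum_id_iz^{w_i}-c,\\
A_i&=(z^{w_i}-1)^2,\\
B_L&=z^{2w(L)}-2\sum_{i\in L}z^{w(L)+w_i}+2|L|\,z^{w(L)}+\sum_{i\in L}A_i-1,\\
\Phi_M&=z^NG_M+(y+1)\sum_LB_L+(y^2-1)\sum_iA_i+(y^3+1).
\end{align*}
For $0\le j<d$ let $f_j(M)$ be the coefficient of $y^{n-1-j}$ in $\Phi_M$. Since $N=O(k^4)$, these integers are computable in polynomial time. Since $\deg(\Phi_M-z^n)\le n-2$, we have $f_0(M)=n=d+4$.

\emph{From a representation to a polytope.} Let $S\subset\PP^2(K)$ represent $M^+$. Then $\La(S,w)$ can be defined over $K$. Its Gale diagram has two one-dimensional cells for each line and $2d_i$ two-dimensional cells for each point $i$. By Euler's formula on the sphere it has $c$ chambers. So $E=z^NG_M$.

The cofaces of rank one at the point $i$ have generating function $\sum y^{|X|}=A_i$. Now apply \eqref{E} to the vectors lying over a line $L$, as a family spanning $\R^2$. The left side consists of the first three terms of $B_L$. The right side is $\sum y^{|X|}-\sum_{i\in L}A_i+1$, where the first sum runs over the cofaces of rank two over $L$. So these cofaces have generating function $B_L$. Subtracting \eqref{E} from \eqref{phi} now gives $\Phi=\Phi_M$, so $\La(S,w)$ has $f$-vector $f(M)$.

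\emph{From a polytope to a representation.} Let $\D$ be defined over $K$, with $f(\D)=f(M)$. We make no assumption on $M$. The face polynomial of $\D$ differs from $\Phi_M$ by a polynomial of degree at most $3$. Put $E_0=z^NG_M$. By the choice of $c$ we have $G_M(1)=-1$. Since $\sum_Lw(L)=\sum_id_iw_i$, we have $G_M'(1)=N$. Hence $E_0(1)=-1$ and $E_0'(1)=0$. The bound $w(L)<N/3$ gives the rest of \eqref{E0}, and also $\deg(\Phi-E_0)\le m+1$. By Lemma~\ref{gap} there is a weighted configuration $S'\subset\PP^2(K)$ with flat polynomial $G_M$.

By Lemma~\ref{labels}(a) we may identify the points of $S'$ with those of $M^+$, preserving weights. The coefficient of $z^{w_i}$ shows that exactly $d_i$ lines of $S'$ pass through $i$. The exponents in $(2W,3W)$ show that $S'$ and $M^+$ have the same two-point lines.

Let $L$ be a longer line of $M^+$, with marker $i$. In $M^+$ the lines through $i$ are $L$ and the $d_i-1$ pairs $\{i,j\}$ with $j\notin L$. These pairs are also lines of $S'$. So $S'$ has exactly one more line through $i$, and it must consist of $i$ and all the remaining points. It is therefore $L$. Thus every line of $M^+$ is a line of $S'$. These lines cover all pairs, so $S'$ has no others, and $S'$ represents $M^+$ over $K$.
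\end{proof}

\begin{proof}[Proof of Corollary~\ref{complexity}]
We use two known results on matroids of rank three, which may be assumed simple. Deciding representability over $\R$ is $\exists\R$-complete \cite{kmm}. An algorithm deciding representability over $\Q$ would decide whether an integer polynomial has a rational zero \cite{stu}. With Theorem~\ref{matroid} these give the two hardness statements.

If $f_0=d+4$, a Gale diagram in $\R^3$ is a certificate. One checks (G2), lists the $O(n^2)$ cells, and obtains the generating functions of the cofaces, rank by rank, by applying \eqref{E} in each subspace spanned by members of the diagram. Then \eqref{phi} gives the $f$-vector. This takes polynomially many arithmetic operations and comparisons of real numbers, and a problem with such a verification lies in $\exists\R$ \cite{ehm}.

Finally, only finitely many families of subsets of the vertices can be the faces of a polytope with a given $f$-vector. For each of them, rational realizability is an existential statement over $\Q$ made of polynomial equations and inequalities. By the four squares theorem it reduces to the existence of a rational zero of a polynomial.
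\end{proof}

The last ingredient is a form of von Staudt's construction. Let $r\ge3$, and let $T\subset\R$ be a finite set containing $0$ and $1$. We write $S(T)\subset\PP^{r-1}(\R)$ for the set of points $[x]$ such that $x\in T^r$ and some coordinate of $x$ equals $1$. It contains the standard frame $[e_1],\dots,[e_r],[e_1+\dots+e_r]$.

\begin{lem}\label{staudt}
Let $\varphi\colon S(T)\to\PP^{r-1}(\R)$ preserve the ranks of all subsets and fix the standard frame. Then $\varphi$ is obtained by applying to all coordinates one map $\tau\colon T\to\R$. This map fixes $0$ and $1$, and preserves all relations $a+b=c$ and $ab=c$ that hold in $T$.
\end{lem}

\begin{proof}
For $i\ne j$ and $a\in T$, the point $[e_i+ae_j]$ lies on the line through $[e_i]$ and $[e_j]$ and differs from $[e_j]$. So its image is $[e_i+\tau_{ij}(a)e_j]$ for some real $\tau_{ij}(a)$, and $\tau_{ij}(0)=0$.

Let $x\in T^r$ with $x_i=1$. Then $x$ is not in the span of the $e_l$, $l\neq i$. For each $j\ne i$, it is in the span of $e_i+x_je_j$ and the $e_l$, $l\ne i,j$. Hence
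\[
\varphi[x]=\Big[e_i+\sum_{j\ne i}\tau_{ij}(x_j)e_j\Big].
\]
The choice $x=e_1+\dots+e_r$ gives $\tau_{ij}(1)=1$. Let $i,j,l$ be distinct. Applying the formula to $e_i+e_l+ae_j$ in two ways gives $\tau_{ij}=\tau_{lj}$. The vector $e_i+ae_j+ae_l$ is in the span of $e_i$ and $e_j+e_l$, which gives $\tau_{ij}=\tau_{il}$. So all the $\tau_{ij}$ equal one map $\tau$.

If $a,b,ab\in T$, then $e_1+ae_2+abe_3$ is in the span of $e_1$ and $e_2+be_3$, so $\tau(ab)=\tau(a)\tau(b)$. If $a,b,a+b\in T$, then $e_1+ae_2+(a+b)e_3$ is in the span of $e_1+be_3$ and $e_2+e_3$, so $\tau(a+b)=\tau(a)+\tau(b)$.
\end{proof}

\begin{lem}\label{rigid}
Let $K_0\subset\R$ be a number field, let $T_0\subset K_0$ be finite, and let $r\ge3$. There are a number field $K_1$ with $K_0\subset K_1\subset\R$ and a finite set $T$ with $T_0\subset T\subset K_1$ that have the following properties.
\begin{enumerate}
\item[\rm(a)] There are at most two embeddings $\iota\colon K_1\to\R$, and only one if $K_0=\Q$. They are the identity on $K_0$.
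\item[\rm(b)] Let $S=S(T)$ carry weights $w$ as in Lemma~\ref{labels}{\rm(b)}. Then $(S,w)$ is spread, and every polytope $\D$ with the $f$-vector of $\La(S,w)$ is projectively equivalent to $\La(\iota S,w)$ for one of these embeddings. If $\D$ is defined over $K$, then $T_0\subset K$.
\end{enumerate}
\end{lem}

\begin{proof}
If $K_0=\Q$, take $K_1=\Q$. Otherwise write $K_0=\Q(\alpha)$ and choose rationals $a<\alpha<b$ such that $[a,b]$ contains no other conjugate of $\alpha$. Take $K_1=K_0\big(\sqrt{(\alpha-a)(b-\alpha)}\big)$. A real embedding of $K_1$ sends $\alpha$ into $[a,b]$, so it fixes $\alpha$. This proves (a).

Enlarge $T_0$ so that $|T_0|\ge6r$. Write $K_1=\Q(\beta)$, and let $g$ be the minimal polynomial of $\beta$, scaled to have integer coefficients. For $t\in T_0$ write $q_tt=g_t(\beta)$, with $q_t$ a positive integer and $g_t$ an integer polynomial. Compute $g(\beta)$, the $g_t(\beta)$ and the $q_t$ from $0,1,-1,\beta$ by additions and multiplications. Let $T$ consist of $T_0$ and all the values met in these computations, including $0,1,-1,\beta$.

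Let $\tau\colon T\to\R$ be as in Lemma~\ref{staudt}. Following the computation of $g(\beta)$ gives $g(\tau(\beta))=0$. So there is an embedding $\iota$ with $\iota(\beta)=\tau(\beta)$, and $\tau=\iota$ on all the computed values. The relations $q_tt=g_t(\beta)$ then give $\tau=\iota$ on all of $T$.

The set $S$ has at least $|T|^{r-1}$ points. For each $i$, a hyperplane contains at most $|T|^{r-2}$ vectors $x\in T^r$ with $x_i=1$. So it contains at most a fraction $r/|T|\le1/6$ of the points, and at most a third of the weight. Thus $(S,w)$ is spread.

Let $\D$ be defined over $K$, possibly $K=\R$. By Theorem~\ref{recog} and Lemma~\ref{labels}(b), it is projectively equivalent to $\La(\varphi S,w)$, where $\varphi\colon S\to\PP^{r-1}(K)$ preserves ranks. After a projective transformation defined over $K$, the map $\varphi$ fixes the standard frame. By Lemma~\ref{staudt} and the above, it is then induced by an embedding $\iota$. Finally, for $t\in T_0$ the point $\varphi[e_1+te_2]=[e_1+te_2]$ lies in $\PP^{r-1}(K)$, so $t\in K$.
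\end{proof}

\begin{proof}[Proof of Theorem~\ref{fields}]
Apply Lemma~\ref{rigid} to a set $T_0$ that generates $K_0$. Take $r=3$ if $d$ is even and $r=4$ if $d$ is odd. Let $k=|S|$ and $N=(d+r+1)/2$, and write $N=kW+2^{k+1}-2+e$ with integers $W$ and $0\le e<k$. Give the points the weights
\[
W+2,\quad W+4,\quad\dots,\quad W+2^{k-1},\quad W+2^k+e .
\]
Their sum is $N$. For large $d$ we have $W>2^{k+1}+k$, so the weights lie in $[W,2W)$ and distinct subsets have distinct weights. Then $\La(S,w)$ has dimension $d$, and it has the required property by Lemma~\ref{rigid}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Pi$ be defined over the number field $K_0$; we may assume that it is full-dimensional. It is a face of $\Pi_1=\Pi\times[0,1]^4$. Let $\Pi_1^*$ be the polar of $\Pi_1$ about the barycenter of its vertices, and let $c_1,\dots,c_s\in K_0^r$ be a Gale diagram of $\Pi_1^*$. Since $\Pi_1$ has at least $\dim\Pi_1+4$ facets, we have $r\ge3$. No $c_j$ is zero, for otherwise some vertex of $\Pi_1$ would lie on all facets but one.

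Apply Lemma~\ref{rigid} to the set $T_0$ of all ratios of two coordinates of one of the $c_j$. Then $S$ contains all the points $[c_j]$. Give its $k$ points the weights $W+2^i$, $1\le i\le k$, where $W=2^{k+1}+s$. Let $f$ be the $f$-vector of $\La(S,w)$ read backwards.

Polarity reverses $f$-vectors and preserves projective equivalence. So by Lemma~\ref{rigid}(b), every polytope with $f$-vector $f$ is projectively equivalent to the polar of some $\La(\iota S,w)$. With Lemma~\ref{rigid}(a) this proves the first property.

Since $\iota$ fixes $K_0$, the configuration $\iota S$ contains each $[c_j]$, with weight at least $s$. So the Gale diagram of $\La(\iota S,w)$ has a subfamily $(b_i)_{i\in X}$ consisting of positive multiples of $c_1,\dots,c_s$. As $\sum c_j=0$, the set $X$ is a coface. Let $C$ be the cone over $\La(\iota S,w)$, and let $V$ be the linear span of the face of $C$ given by $X$.

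The image of $C$ modulo $V$ is generated by the images of the vertices indexed by $X$. Their linear dependencies are the restrictions to $X$ of the dependencies among all the vertices, that is the vectors $(\langle\lambda,b_i\rangle)_{i\in X}$. Up to positive rescaling, these are the dependencies of the vertices of $\Pi_1^*$. So the image of $C$ is linearly isomorphic to the cone over $\Pi_1^*$. Its dual is the face $C^\vee\cap V^\perp$ of the dual cone $C^\vee$, and this face is thus isomorphic to the cone over $\Pi_1$. Hence the polar of $\La(\iota S,w)$ has a face projectively equivalent to $\Pi_1$, and therefore one projectively equivalent to $\Pi$. This proves the second property.

For the converse, the existence of a polytope with $f$-vector $f$ is a first-order statement about ordered fields. By Tarski's theorem it holds over the real algebraic numbers if it holds over $\R$. So some algebraic polytope has $f$-vector $f$, and $\Pi$ is projectively equivalent to one of its faces.
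\end{proof}

\end{document}
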